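\documentclass[10pt,leqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,mathtools}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\def\P{{\mathbb P}}
\def\N{{\mathbb N}}
\def\R{{\mathbb R}}
\def\EE{{\mathbb E}}
\def\KO{{\mathcal O}}
\def\SA{{\mathscr A}}
\def\SM{{\mathscr M}}
\def\SQ{{\mathscr Q}}
\def\SX{{\mathscr X}}
\def\Xan{{X^{\mathrm{an}}}}
\def\Xlin{{X^{\mathrm{lin}}}}
\def\CPSH{{\mathrm{CPSH}}}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\adj}{adj}
\newcommand{\metr}{{\|\hspace{1ex}\|}}

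\title[A determinantal solution of the Monge--Amp\`ere equation]{A determinantal solution of the non-Archimedean Monge--Amp\`ere equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L$ be an ample line bundle on a smooth projective variety over an arbitrary complete non-Archimedean field.
We solve the Monge--Amp\`ere equation for $L$ by an explicit formula, without using resolution of singularities.
For a measure on a skeleton, the Vandermonde determinants of any equidistributed system of nodes define semipositive metrics which converge uniformly to the solution.
We determine the compact sets on which every measure has a continuous solution.
With random nodes the formula applies to all non-pluripolar measures, and this gives a necessary and sufficient condition for a Radon measure to have a continuous solution.
\end{abstract}

\maketitle
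\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K$ be a complete non-Archimedean field, $X$ a smooth projective variety over $K$ of dimension $n\geq 1$, and $L$ an ample line bundle on $X$.
After replacing $K$ by $H^0(X,\KO_X)$, we may assume that $X$ is geometrically connected.
Fix a Fubini--Study metric $\metr$ of $L$.
Given a Radon probability measure $\mu$ on the Berkovich space $\Xan$, the \emph{non-Archimedean Calabi--Yau problem} is to find a continuous function $\varphi$ such that $\metr e^{-\varphi}$ is semipositive and
\begin{equation}\label{MA}
\MA(\varphi)\coloneqq \deg_L(X)^{-1}\,c_1(L,\metr e^{-\varphi})^{\wedge n}=\mu .
\end{equation}
We call such a function a \emph{continuous solution}.
By a theorem of Yuan and Zhang \cite{YZ}, it is unique up to an additive constant.

For $K$ discretely valued of residue characteristic zero, Boucksom, Favre and Jonsson found a continuous solution whenever $\mu$ is supported on the skeleton of a projective SNC-model \cite{BFJ15,BFJ16}; an algebraicity hypothesis was removed in \cite{BGJKM}.
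Their variational method was carried over to equicharacteristic $p$ by Gubler, Jell, K\"unnemann and Martin \cite{GJKM}, and to mixed characteristic by Fang, Gubler and K\"unnemann \cite[Theorem 1.2]{FGK}.
Both papers assume resolution and embedded resolution of singularities.
Over a trivially valued field of characteristic zero, Boucksom and Jonsson obtained possibly singular solutions for all measures of finite energy \cite{BJ22}.
The envelope property, on which the method depends, was recently extended to unibranch varieties by Wu in equicharacteristic zero, for discrete or trivial valuations \cite{Wu}, and by Fang, Han and Xia over algebraically closed trivially valued fields \cite{FHX}.
Fang solved a related equation for finitely supported measures without this property \cite{Fang}.

The variational method produces the solution by compactness and gives no formula for it.
Over the complex numbers, Berman conjectured that the solution for a volume form is a limit of integrals of logarithms of Vandermonde determinants \cite[\S 6]{Be17}, \cite{Be21}.
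He proved a toric analogue, in which determinants become permanents \cite{Be13}.
In a similar spirit, Kalinin, Lupercio, Serrano and Shkolnikov approximate solutions of the real Monge--Amp\`ere equation in the plane by tropical curves through given points \cite{KLSS}.
On Berkovich spaces, Vandermonde determinants have been used in the opposite direction: the Fekete points of a given metric equidistribute to its Monge--Amp\`ere measure \cite{BE,BGM}.

We show that Vandermonde determinants solve \eqref{MA} over every field $K$.
Put $V_m=H^0(X,L^{\otimes m})$ and $N=N_m=\dim V_m$, where $m$ is large.
For $x\in\Xan$ let
\[
T(x)\coloneqq\sup\Bigl\{\frac1m\log\frac{\sup_{\Xan}\|s\|}{\|s(x)\|}\ \Big|\ m\geq1,\ 0\neq s\in V_m\Bigr\}\in[0,\infty].
\]
The set $\Xlin=\{T<\infty\}$ is dense in $\Xan$, and we fix a base point $o\in\Xlin$.
A subset of $\Xan$ is called \emph{bounded} if $T$ is bounded on it. Skeleta are bounded.
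Choose a basis $e_1,\dots,e_N$ of $V_m$ and let
\[
D(x_1,\dots,x_N)\coloneqq\log\Bigl\|\sum_{\pi\in S_N}\operatorname{sgn}(\pi)\,e_{\pi(1)}\otimes\dots\otimes e_{\pi(N)}\Bigr\|_{x_1,\dots,x_N},
\]
where $\metr_{x_1,\dots,x_N}$ is the tensor product over $K$ of the seminorms $s\mapsto\|s(x_i)\|$.
With a system of \emph{nodes} $y=(y_1,\dots,y_{N-1})\in(\Xan)^{N-1}$ satisfying $D(o,y)>-\infty$ we associate
\begin{equation}\label{formula}
u_y(x)\coloneqq\frac{D(x,y)-D(o,y)}{m},\qquad \mu_y\coloneqq\frac1{N-1}\sum_{i}\delta_{y_i}.
\end{equation}
If the nodes lie in $\Xlin$, repetitions being allowed, then $u_y$ is defined and $\metr e^{-u_y}$ is a continuous semipositive metric.
Our first result removes both resolution hypotheses from \cite[Theorem 1.2]{FGK} and computes the solution.

\begin{theo}\label{intro-skeleton}
Let $K$ be discretely valued and let $\mu$ be a Radon probability measure on the skeleton $\Sigma$ of a projective SNC-model of $X$.
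Then \eqref{MA} has a unique continuous solution $\varphi$ with $\varphi(o)=0$.
For arbitrary nodes $y(m)\in\Sigma^{N_m-1}$ we have
\[
\mu_{y(m)}\to\mu\ \text{ weakly}\quad\Longleftrightarrow\quad u_{y(m)}\to\varphi\ \text{ uniformly on }\Xan .
\]
\end{theo}

In the next two theorems $K$ is arbitrary.
The first one gives the optimal hypothesis on the support.

\begin{theo}\label{intro-support}
Let $\Sigma\subset\Xan$ be compact.
Every Radon probability measure $\mu$ on $\Sigma$ has a continuous solution if and only if $\Sigma$ is bounded.
In this case the solution with $\varphi(o)=0$ satisfies
\[
\lim_{m\to\infty}\int\sup_{\Xan}|u_y-\varphi|\;d\mu^{\otimes(N_m-1)}(y)=0 .
\]
\end{theo}

The second one makes no assumption on the support.
A set is \emph{pluripolar} if it is contained in $\{u=-\infty\}$ for some $u\not\equiv-\infty$ which is the limit of a decreasing net of continuous functions defining semipositive metrics.
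A measure is \emph{non-pluripolar} if it vanishes on pluripolar Borel sets.

\begin{theo}\label{intro-general}
Let $\mu$ be a Radon probability measure on $\Xan$.
\begin{enumerate}
\item If $\mu$ is non-pluripolar, then the limit
\[
U_\mu(x)=\lim_{m\to\infty}\int u_y(x)\,d\mu^{\otimes(N_m-1)}(y)
\]
exists for all $x\in\Xlin$.
There is a net of continuous functions $\psi_i$ defining semipositive metrics which decreases to $U_\mu$ on $\Xlin$, and $\MA(\psi_i)\to\mu$ weakly for every such net.
\item Equation \eqref{MA} has a continuous solution if and only if $\mu$ is non-pluripolar and $U_\mu$ extends continuously to $\Xan$. The extension is then a solution.
\end{enumerate}
\end{theo}

For $\P^1$ over an algebraically closed field, $U_\mu$ is the logarithmic potential of $\mu$, so (ii) extends the classical criterion to all dimensions.
We do not obtain a rate of convergence.
We also leave open whether the convergence in (i) is uniform when the solution is continuous but the support of $\mu$ is unbounded.

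The Pl\"ucker relations enter the proofs in two ways.
They show that \emph{every} system of nodes in $\Xlin$, completed by $o$, is a Fekete configuration for the metric which it defines (Lemma \ref{fekete}). This is why Theorem \ref{intro-skeleton} needs neither randomness nor general position.
They also show that a single random node has little influence on $u_y$ (Lemma \ref{one-node}).
In both cases Lagrange interpolation yields approximate solutions, and these converge by Proposition \ref{rigidity}.
As a tool we need continuity of envelopes on $X$, for which we include a direct proof.

\section{Semipositive metrics, energy and volumes}

We fix an embedding $X\subsetneq\P^M_K$ with $L^{\otimes q}=\KO(1)|_X$ and take for $\metr$ the $q$-th root of the standard metric.
A \emph{Fubini--Study function} (\emph{FS function}) is a function $m^{-1}\log\max_jc_j\|s_j\|$, where $c_j>0$ and the finitely many $s_j\in V_m$ have no common zero.
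Let $\CPSH$ be the uniform closure of the set of FS functions.
It consists of the continuous $\varphi$ for which $\metr e^{-\varphi}$ is semipositive \cite[\S 7]{BE}.
It is convex, contains $0$, and is stable under maxima and addition of constants.
Let $\SQ$ be the set of functions $u\colon\Xan\to[-\infty,\infty)$, $u\not\equiv-\infty$, with $\max(u,c)\in\CPSH$ for all $c\in\R$.
Then
\[
T(x)=\sup_{u\in\CPSH}(\sup u-u(x))=\sup_{u\in\SQ}(\sup u-u(x)).
\]
In particular $-T(x)\leq u(x)-u(o)\leq T(o)$ for $u\in\SQ$.
We write $\osc f=\sup f-\inf f$, and $P(f)=\sup\{\varphi\in\CPSH\mid\varphi\leq f\}$ for $f\in C^0(\Xan)$.

We use the following known facts.
The mixed Monge--Amp\`ere measures $\omega_{\varphi_1}\wedge\dots\wedge\omega_{\varphi_n}$ of $\varphi_i\in\CPSH$ are normalized to have mass one.

\begin{enumerate}
\item[(F1)]
The mixed measures are symmetric, affine in each variable, local, continuous under uniform limits, and compatible with extension of the ground field \cite[\S 8]{BE}.
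If $\Theta$ is a product of $n-1$ factors $\omega_{\varphi_i}$, then $\langle f,g\rangle_\Theta=-\int f\,dd^cg\wedge\Theta$ is symmetric and positive semidefinite on the span of $\CPSH$, where $dd^c(\varphi-\psi)=\omega_\varphi-\omega_\psi$; see \cite[Theorem 2.1]{YZ} and \cite[\S 1.2]{BJ23}.
\item[(F2)]
The energy $E$, given by $E(0)=0$ and $E(\psi)-E(\varphi)=\frac1{n+1}\sum_{j=0}^n\int(\psi-\varphi)\,\omega_\varphi^j\wedge\omega_\psi^{n-j}$, is increasing. By (F1) it satisfies
\[
\int(\psi-\varphi)\MA(\psi)\leq E(\psi)-E(\varphi)\leq\int(\psi-\varphi)\MA(\varphi).
\]
\item[(F3)]
If $w$ is an FS function, then $\MA(w)$ has finite support $\Gamma(w)$, and $\varphi-w$ attains its maximum on $\Gamma(w)$ for every $\varphi\in\CPSH$.
Indeed, over a suitable extension of $K$ the function $w$ comes from an ample model, and $\Gamma(w)$ is the image of its Shilov boundary \cite[\S\S 6, 8]{BE}.
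The functions $k(w_1-w_2)$, with $k\in\N$ and FS functions $w_1,w_2$, are dense in $C^0(\Xan)$ \cite[\S 5]{BE}.
\item[(F4)]
There is a constant $C_0$ with $\sup\varphi\leq\int\varphi\MA(0)+C_0$ for all $\varphi\in\CPSH$.
This is the submean value property, which holds since $X$ is irreducible \cite[\S 1]{BJ23}.
\item[(F5)]
For $\varphi\in\CPSH$, the norm $\|s\|_\varphi=\sup\|s\|e^{-m\varphi}$ on $V_m$ induces a norm on $\det V_m$.
If $\xi$ generates $\det V_m$, then by \cite[Theorem A]{BE}
\[
\vol_m(\psi,\varphi)\coloneqq\frac1{mN}\log\frac{\|\xi\|_\varphi}{\|\xi\|_\psi}\longrightarrow E(\psi)-E(\varphi)\qquad(m\to\infty).
\]
\item[(F6)]
If $P(f)$ is continuous for all $f\in C^0(\Xan)$, then $\MA(P(f))$ is supported on $\{P(f)=f\}$ \cite[Corollary B]{BGM}.
\end{enumerate}

The norm of $\xi$ in (F5) is the infimum of $\prod\|v_i\|_\varphi$ over all decompositions $\xi=v_1\wedge\dots\wedge v_N$.
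It is multiplicative in exact sequences \cite[\S 2]{BE}.
Hence, if $\varphi\leq\psi$ and if $\xi_W$ generates the determinant of a subspace $W\subset V_m$, then
\begin{equation}\label{subspace}
mN\vol_m(\psi,\varphi)\geq\log\bigl(\|\xi_W\|_\varphi/\|\xi_W\|_\psi\bigr).
\end{equation}
If $f$ and $g$ lie in the difference set $\CPSH-\CPSH$, then $|\langle f,g\rangle_\Theta|\leq\osc g$. Therefore
\begin{equation}\label{CLN}
\Bigl|\int f\,(\MA(\varphi)-\MA(\psi))\Bigr|\leq n\osc(\varphi-\psi).
\end{equation}
Together with (F4) this gives
\begin{equation}\label{integrable}
\int(\sup u-u)\MA(\varphi)\leq C_0+n\osc\varphi\qquad(u,\varphi\in\CPSH).
\end{equation}
It follows that $\MA(\varphi)$ is non-pluripolar and that $\Gamma(w)\subset\Xlin$.
Applying (F3) to approximations of bump functions, we see that $\Xlin$ is dense.

\begin{lemma}\label{hartogs}
For $f\in C^0(\Xan)$ and $\varepsilon>0$ there is a finite set $F\subset\Xlin$ such that $\sup(u-f)\leq\max_F(u-f)+\varepsilon$ for all $u\in\SQ$.
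\end{lemma}

\begin{proof}
We may assume that $u\in\CPSH$ and $f=k(w_1-w_2)$.
Apply (F3) to $\varphi=(u+kw_2)/(k+1)$ and $w=kw_1/(k+1)$.
\end{proof}

The next estimate uses B\l ocki's method \cite{Bl}; see also \cite{BJ23}.
We put $I(\varphi,\psi)=\int(\psi-\varphi)(\MA(\varphi)-\MA(\psi))$.

\begin{lemma}\label{cauchy}
Given $c,\varepsilon>0$, there is $\eta=\eta(n,c,\varepsilon)>0$ with the following property.
If $\varphi,\psi,u\in\CPSH$ satisfy $\osc(\psi-\varphi)\leq c$, $\osc(u-\varphi)\leq c$ and $I(\varphi,\psi)\leq\eta$, then
$|\int(\psi-\varphi)(\MA(u)-\MA(\varphi))|\leq\varepsilon$.
\end{lemma}

\begin{proof}
Put $h=\psi-\varphi$, $\chi=(\varphi+\psi)/2$ and $b_j=\langle h,h\rangle_{\omega_u^j\wedge\omega_\chi^{n-1-j}}$.
Then $b_0\leq I(\varphi,\psi)$.
For $\Theta=\omega_u^j\wedge\omega_\chi^{n-2-j}$, the Cauchy--Schwarz inequality yields
\[
b_{j+1}-b_j=\langle h,u-\chi\rangle_{\omega_\psi\wedge\Theta}-\langle h,u-\chi\rangle_{\omega_\varphi\wedge\Theta}\leq4\sqrt{cb_j}.
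\]
So all $b_j$ tend to zero with $\eta$.
Up to sign, the integral in question is the sum of the $\langle h,u-\varphi\rangle_{\omega_u^j\wedge\omega_\varphi^{n-1-j}}$, and the $j$-th term is bounded by $(2^{n-1}cb_j)^{1/2}$.
\end{proof}

We say that $0\neq s\in V_m$ is \emph{$\varepsilon$-peaking at $x$ for $\psi$} if $\|s(x)\|e^{-m\psi(x)}\geq e^{-m\varepsilon}\|s\|_\psi$.

\begin{lemma}\label{peak}
For $\varepsilon,t>0$ there is $\kappa=\kappa(n,\varepsilon,t)>0$ such that the following holds for all $\psi\in\CPSH$, all $m\geq m_0(\psi,\varepsilon,t)$ and all $x\in\Xan$.
\begin{enumerate}
\item Some $s\in V_m$ is $\varepsilon$-peaking at $x$ for $\psi$.
\item If $T(x)+\osc\psi\leq t$, then there is a subspace $W\subset V_m$ with $\dim W\geq\kappa N$ whose non-zero elements are $\varepsilon$-peaking at $x$ for $\psi$.
\item If $T(x)+\osc\psi\leq t$ and $\psi\geq\varphi\in\CPSH$, then $\psi(x)-\varphi(x)\leq\varepsilon+\kappa^{-1}(E(\psi)-E(\varphi))$.
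\end{enumerate}
\end{lemma}

\begin{proof}
For (i) we may assume that $\psi=l^{-1}\log\max c_j\|s_j\|$.
One of the $s_j$ is $0$-peaking at $x$, and so are its powers.
To reach every large degree, multiply by a member of a fixed finite set of sections which generate $l$ consecutive powers of $L$.
This loses only a constant factor.

For (ii) put $\tau=\min(1/2,\varepsilon/2t)$ and $k=\lfloor\tau m\rfloor$.
All non-zero elements of $V_k$ are $t$-peaking at $x$.
So we can take $\kappa=\tau^n/2$ and $W=sV_k$, where $s\in V_{m-k}$ is $\varepsilon/2$-peaking at $x$.

On $W$ we have $\metr_\varphi\geq e^{m(\psi(x)-\varphi(x)-\varepsilon)}\metr_\psi$.
Thus (iii) follows from \eqref{subspace} and (F5).
\end{proof}

\section{Envelopes and majorants}

Let $K'$ be a complete, algebraically closed and non-trivially valued extension of $K$.
Let $S$ be the set of $K'$-points $a$ of the affine cone over $X$ with $|a|=\max|a_i|=1$.
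Its image in $\Xan$ is dense.
For a function $f$ on $\Xan$ and $a\in S$ put
\[
f^\rho(a)=\sup\{f(b)\mid b\in S,\ |b-a|\leq\rho\}.
\]
An FS function is constant on all balls of some fixed radius.
So (F3) shows that $f^\rho\to f$ uniformly as $\rho\to0$, for every $f\in C^0(\Xan)$.
The following lemma is modelled on Demailly's regularization in the complex case.

\begin{lemma}\label{regularization}
There is $\gamma\in|K'^\times|$ with the following property.
Let $c,\varepsilon>0$ and let $\rho\in|K'^\times|$ be small in terms of $c$ and $\varepsilon$.
Then for every FS function $u$ with $-c\leq u\leq0$ there is an FS function $v$ with $u^{\gamma\rho}\leq v\leq u^\rho+\varepsilon$ on $S$.
\end{lemma}

\begin{proof}
Choose forms over the valuation ring $K^\circ$, of a common degree $d\geq2$, which define $X$ as a scheme.
Put $k=M-n$.
The $k\times k$ minors $\Delta$ of their Jacobian matrix have degree $d'=k(d-1)$.
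They have no common zero on $X$, since $X$ is smooth.
Choose $\gamma\leq1$ with $\max_\Delta|\Delta|^2\geq\gamma$ on $S$.

Fix $\Delta$ and let $H$ be the vector of the $k$ forms involved.
Split the variables as $a=(a',a'')$ and the Jacobian matrix of $H$ as $(J',J'')$, where $\Delta=\det J''$.
Taylor expansion gives
\[
H(a'+\Delta^2t,a''+\Delta z)-H(a)=\Delta^2J't+\Delta J''z+\Delta^2R(a,t,z),
\]
where $R$ is polynomial over $K^\circ$ and has order at least two in $(t,z)$.
The equation
\begin{equation}\label{fixed-point}
z=-\adj(J'')\bigl(J't+R(a,t,z)\bigr)
\end{equation}
has a unique solution $z(a,t)\in K^\circ[a][[t]]^k$ with $z(a,0)=0$.
Put $\Phi(a,t)=a+(\Delta^2t,\Delta z(a,t))$, so that $H(\Phi(a,t))=H(a)$.
If $a$ has weight $1$ and $t$ has weight $1-2d'$, then $z$ is homogeneous of weight $1-d'$ and $\Phi$ is homogeneous of weight $1$.
For a form $s$ of degree $m$ we thus get
\[
s(\Phi(a,t))=\sum_\alpha s_{\Delta,\alpha}(a)t^\alpha
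\]
with forms $s_{\Delta,\alpha}$ over $K$ of degree $m+(2d'-1)|\alpha|$.

Let $a\in S$ and $|t|\leq\rho<1$.
Then $|\Phi(a,t)-a|\leq\rho$, and we claim that $\Phi(a,t)\in S$.
This is trivial if $\Delta(a)=0$.
Otherwise $H$ defines the cone near $a$, so all equations of the cone vanish on the power series $\Phi(a,\cdot)$.
Conversely, assume that $|\Delta(a)|^2\geq\gamma$ and that $b\in S$ satisfies $|b-a|\leq\gamma\rho$.
Write $b-a=(\Delta^2t,\Delta z_0)$.
Then $|t|,|z_0|\leq\rho$ and $z_0$ solves \eqref{fixed-point}.
The right hand side of \eqref{fixed-point} is a contraction on $\{|z|\leq\rho\}$, so $b=\Phi(a,t)$.

Now write $u=(qm)^{-1}\log\max_jc_j|s_j|$ on $S$, with forms $s_j$ of degree $m$, and put
\[
v_0=(qm)^{-1}\log\max_{j,\Delta,\alpha}c_j\rho^{|\alpha|}|(s_j)_{\Delta,\alpha}| .
\]
The Gauss norm of a power series is its supremum on the polydisc.
Hence $u^{\gamma\rho}\leq v_0\leq u^\rho\leq0$.
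Letting $\rho\to1$, we see that $c_j|(s_j)_{\Delta,\alpha}|\leq1$ on $S$.
As $v_0\geq-c$, only the terms with $|\alpha|\leq l\coloneqq\lfloor cqm/\log(1/\rho)\rfloor$ matter.
Multiply each of them by all monomials of the degree needed to reach $m'=m+(2d'-1)l$.
This shows that $v=(m/m')v_0$ is an FS function.
Finally $0\leq v-v_0\leq2d'qc^2/\log(1/\rho)$.
\end{proof}

\begin{theo}\label{envelope}
We have $P(f)\in\CPSH$ for all $f\in C^0(\Xan)$.
\end{theo}

\begin{proof}
We may assume that $-c\leq f\leq0$.
Then $P(f)$ is the supremum of the directed family $\SA$ of FS functions $u$ with $-c\leq u\leq f$.
Given $\varepsilon>0$, choose $\rho<1$ as in Lemma \ref{regularization} with $f^\rho\leq f+\varepsilon$, and put $r=\gamma\rho$.
For $u\in\SA$, the function $\tilde u=\max(v-2\varepsilon,-c)$ lies in $\SA$ and satisfies $u^r\leq\tilde u+2\varepsilon$.

For $a\in S$, consider the FS function $w_a(b)=q^{-1}\log\max(r,|a\wedge b|)$ on $X_{K'}$.
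Its oscillation is bounded independently of $a$.
It is minimal exactly on the strictly analytic domain $B_a=\{|a\wedge b|\leq r\}$.
By (F3), applied to $\varphi=0$, the measure $\MA(w_a)$ has an atom in $B_a$.
This atom has mass at least $\beta=(q^n\deg_LX)^{-1}$, because $qw_a$ comes from a model of $\KO(1)$.

Choose $u_0\in\SA$ with $E(u_0)\geq\sup_\SA E-\eta$.
If $u_0\leq u_1\in\SA$, then (F2) gives
\[
I(u_0,u_1)\leq\int(u_1-u_0)\MA(u_0)\leq(n+1)\eta .
\]
By Lemma \ref{cauchy} on $X_{K'}$, we can fix $\eta$ such that $\int(u_1-u_0)\MA(w_a)<\beta\varepsilon$ for all such $u_1$ and all $a\in S$.
Then $u_1<u_0+\varepsilon$ at some point of $B_a$, and hence at some $K'$-point of $B_a$.
Such a point has a representative $b\in S$ with $|b-a|\leq r$.
Given $u\in\SA$, we apply this to $u_1=\max(\tilde u,u_0)$ and get
\[
u(a)\leq u^r(b)\leq\tilde u(b)+2\varepsilon\leq u_0(b)+3\varepsilon\leq u_0^r(a)+3\varepsilon\leq\tilde u_0(a)+5\varepsilon .
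\]
By density, $u\leq\tilde u_0+5\varepsilon$ on $\Xan$.
Thus $\tilde u_0\leq P(f)\leq\tilde u_0+5\varepsilon$.
\end{proof}

We may now use (F6).
The remaining results of this section are analogues of results in the trivially valued theory \cite{BJ22}.

\begin{lemma}\label{usc}
Let $w$ be an FS function, $x\in\Gamma(w)$ and $c,\varepsilon>0$.
There is a neighbourhood of $x$ on which $u\leq u(x)+2\varepsilon$ for all $u\in\CPSH$ with $\osc(u-w)\leq c$.
\end{lemma}

\begin{proof}
Choose a continuous $f\geq0$ with $f(x)=0$ and $f=1$ on $\Gamma(w)\setminus\{x\}$.
Put $w_\tau=P(w-\tau f)$ for $\tau>0$.
By (F2) and (F6),
\[
\int(w-w_\tau)\MA(w)\leq\int(w-w_\tau)\MA(w_\tau)=\tau\int f\MA(w_\tau).
\]
We have $w-w_\tau\geq\tau f$, and $\MA(w_\tau)\to\MA(w)$ as $\tau\to0$.
Hence $(w-w_\tau)(x)/\tau\to0$.
Fix $\tau$ such that $g=c(w-w_\tau)/\tau$ satisfies $g(x)<\varepsilon$.
The function $u-w-g$ is a positive multiple of $\varphi-w$ for a convex combination $\varphi$ of $u$ and $w_\tau$.
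It is at most $(u-w)(x)$ on $\Gamma(w)$, and so everywhere by (F3).
The neighbourhood $\{g<\varepsilon,\ w<w(x)+\varepsilon\}$ has the required property.
\end{proof}

\begin{prop}\label{majorant}
Let $v$ be the supremum of a non-empty family $\SA\subset\SQ$ which is uniformly bounded above.
For every bounded set $B$ and every $\varepsilon>0$ there is $\psi\in\CPSH$ with $v\leq\psi$ on $\Xan$ and $\psi\leq v+\varepsilon$ on $B$.
\end{prop}

\begin{proof}
The function $v$ is bounded below on $B$.
Truncating, taking finite maxima and approximating from below, we may therefore assume that $\SA$ is a uniformly bounded directed family of FS functions.
Let $\eta>0$ and choose $w\in\SA$ with $E(w)\geq\sup_\SA E-\eta$.
By Lemma \ref{usc}, there is a continuous $f$ with $v\leq f\leq\sup v$ and with $f\leq v+\eta$ on $\Gamma(w)$.
Then $\psi=P(f)$ satisfies $v\leq\psi\leq\sup v$.
Choose $w'\in\SA$ with $w'\geq w$ and with $w'\geq v-\eta$ on $\Gamma(w)$.
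By (F2),
\[
E(\psi)-E(w)\leq\int(w'-w)\MA(w)+2\eta\leq(n+3)\eta .
\]
For small $\eta$, Lemma \ref{peak}(iii) gives $\psi\leq w+\varepsilon$ on $B$.
\end{proof}

\begin{cor}\label{limits}
Let $U\colon\Xlin\to\R$ be the pointwise limit on $\Xlin$ of a net $(u_j)$ in $\SQ$, and let $\SM(U)=\{\psi\in\CPSH\mid\psi\geq U\text{ on }\Xlin\}$.
\begin{enumerate}
\item If $f\in C^0(\Xan)$ and $f\geq U$ on $\Xlin$, then $P(f)\in\SM(U)$.
\item $\SM(U)$ is a decreasing net which converges to $U$ uniformly on bounded sets. In particular, the restriction of $U$ to a bounded set is continuous.
\end{enumerate}
\end{cor}

\begin{proof}
In (i), Lemma \ref{hartogs} shows that eventually $u_j\leq f+\varepsilon$, and hence $u_j\leq P(f)+\varepsilon$.
This proves (i).
Applying it to minima, we see that $\SM(U)$ is directed.
Proposition \ref{majorant} for the tails of $(u_j)$ shows that $\SM(U)$ converges pointwise to $U$.
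To prove uniform convergence on a bounded set $B$, we may replace $U$ by $\max(U,\inf_BU)$.
Then the net $\SM(U)$ is eventually uniformly bounded, so $E$ converges along it.
Now apply Lemma \ref{peak}(iii).
\end{proof}

\section{Vandermonde determinants}

From now on, $m$ is so large that $V_m$ has no base points and $N\geq4$.
By definition, $e^{D(x_1,\dots,x_N)}$ is the infimum of $\max_k\prod_i\|v_{ki}(x_i)\|$ over all ways of writing the alternating tensor as $\sum_kv_{k1}\otimes\dots\otimes v_{kN}$.
So $D$ is symmetric and upper semicontinuous on $(\Xan)^N$.
For a linear form $\ell$ on $V_m$, let $\|\ell\|_x\in[0,\infty]$ be its operator norm for the seminorm $s\mapsto\|s(x)\|$.
Write $[\ell_1,\dots,\ell_N]=\det(\ell_i(e_j))$.

\begin{lemma}\label{pluecker}
\begin{enumerate}
\item $e^{D(x_1,\dots,x_N)}=\sup|[\ell_1,\dots,\ell_N]|/\prod_i\|\ell_i\|_{x_i}$, where the $\ell_i$ run through the non-zero linear forms on $V_m$.
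\item If $D(o,y)>-\infty$, then $u_y\in\SQ$. If $y\in(\Xlin)^{N-1}$, then $D(o,y)>-\infty$ and $u_y\in\CPSH$.
\item For $r\in(\Xan)^{N-2}$ and $a,b,c,d\in\Xan$ we have
\[
D(a,b,r)+D(c,d,r)\leq\max\{D(a,c,r)+D(b,d,r),\ D(a,d,r)+D(b,c,r)\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Up to a factor arbitrarily close to $1$, every ultrametric seminorm on $V_m$ agrees with one which has an orthogonal basis.
So we may compute with such seminorms.
Any $k$ of them, with orthogonal bases as variables, define a Gauss seminorm on the polynomial ring $\operatorname{Sym}(V_m^{\oplus k})$.
It is multiplicative, and it restricts to the tensor seminorm on multilinear polynomials.

For $k=N$ this gives (i), the supremum being attained at members of the dual bases.
It also shows that $D(\cdot,y)$ is uniformly approximated by functions $\log\max_jc_j\|s_j\|$, which proves the first part of (ii).
Points of $\Xlin$ define norms on $V_m$.
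So for nodes in $\Xlin$, the function $D(\cdot,y)$ is finite everywhere by (i), and the second part follows.
For (iii), take $k=N+2$ and apply the Gauss seminorm to the Pl\"ucker relation
\[
[\ell_a,\ell_b,\ell_r][\ell_c,\ell_d,\ell_r]=[\ell_a,\ell_c,\ell_r][\ell_b,\ell_d,\ell_r]-[\ell_a,\ell_d,\ell_r][\ell_b,\ell_c,\ell_r].\qedhere
\]
\end{proof}

Inequality (iii) is the three-term exchange relation for valuated matroids in the sense of Dress and Wenzel \cite{DW}.

Let $(y_1,\dots,y_N)$ be a configuration at which $D$ is finite.
Its \emph{Lagrange functions} are
\[
\Lambda_i(x)=\frac1m\bigl(D(y_1,\dots,y_{i-1},x,y_{i+1},\dots,y_N)-D(y_1,\dots,y_N)\bigr).
\]
Given $\eta>0$, choose $\ell_1,\dots,\ell_N$ which attain the supremum in Lemma \ref{pluecker}(i) for this configuration up to the factor $e^{-\eta}$.
Put $\lambda_i=\|\ell_i\|_{y_i}$ and let $s_1,\dots,s_N\in V_m$ be the dual basis.
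By Cramer's rule, $|\ell(s_i)|\leq\|\ell\|_x\lambda_i^{-1}e^{m\Lambda_i(x)+\eta}$ whenever $\|\ell\|_x$ is finite.
By duality,
\begin{equation}\label{cramer}
\|s_i(x)\|\leq\lambda_i^{-1}e^{m\Lambda_i(x)+\eta}\qquad(x\in\Xan).
\end{equation}
The definition of $\lambda_i$ gives
\begin{equation}\label{evaluation}
|\ell_i(s)|\leq\lambda_ie^{m\varphi(y_i)}\|s\|_\varphi\qquad(s\in V_m,\ \varphi\in\CPSH).
\end{equation}

\begin{lemma}\label{lagrange}
Let $\psi,w\in\CPSH$ and $J\subset\{1,\dots,N\}$.
If $t_i\in\R$ and $\Lambda_i+t_i\leq\psi$ for all $i\in J$, then
\[
\frac1N\sum_{i\in J}(t_i-w(y_i))_+\leq\vol_m(\max(\psi,w),w).
\]
\end{lemma}

\begin{proof}
We may assume that $\psi\geq w$ and that $t_i>w(y_i)$ for all $i\in J$.
Put $\xi_W=\bigwedge_{i\in J}s_i$.
By \eqref{cramer}, we have $\|\xi_W\|_\psi\leq\prod_J\lambda_i^{-1}e^{\eta-mt_i}$.
The form $\bigwedge_J\ell_i$ takes the value $1$ on $\xi_W$.
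So \eqref{evaluation} and the ultrametric inequality give $\|\xi_W\|_w\geq\prod_J\lambda_i^{-1}e^{-mw(y_i)}$.
Use \eqref{subspace} and let $\eta\to0$.
\end{proof}

\begin{lemma}\label{fekete}
Let $y\in(\Xlin)^{N-1}$ and put $y_N=o$.
\begin{enumerate}
\item We have $\Lambda_i+u_y(y_i)\leq u_y$ for $i=1,\dots,N$.
\item Choose the $\ell_i$ with $\eta=1$. Let $\varphi\in\CPSH$ and $h=\varphi-u_y$. If $s\in V_m$ is $\varepsilon$-peaking at $x\in\Xan$ for $\varphi$, then
\[
h(x)\leq\varepsilon+\frac1m+\max\{h(y_i)\mid\ell_i(s)\neq0\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $i=N$, statement (i) is an equality.
For $i<N$, let $r$ be $y$ with $y_i$ omitted.
Lemma \ref{pluecker}(iii) with $c=d=y_i$ reads
\[
D(x,o,r)+D(y_i,y_i,r)\leq D(x,y_i,r)+D(o,y_i,r),
\]
which is (i).
For (ii), write $s=\sum\ell_i(s)s_i$.
By (i), \eqref{cramer} and \eqref{evaluation}, we get $\|s(x)\|e^{-mu_y(x)}\leq\|s\|_\varphi\max\{e^{1+mh(y_i)}\mid\ell_i(s)\neq0\}$.
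\end{proof}

Expanding the determinant in the basis $(s_i)$, one sees from (i) and \eqref{cramer} that $(y,o)$ maximizes $D(x_1,\dots,x_N)-m\sum u_y(x_i)$.
This is the Fekete property mentioned in the introduction.

\section{Approximate solutions}

In this section and the next one, $\mu$ is a non-pluripolar Radon probability measure.
We put $d_\mu(u,v)=\int\min(|u-v|,1)\,d\mu$.

For any Radon probability measure $\nu$ let $F_\nu(\varphi)=E(\varphi)-\int\varphi\,d\nu$.
Let $\varphi\in\CPSH$, $f\in\CPSH-\CPSH$ and $\tau\in\R$, and put $\varphi_\tau=P(\varphi+\tau f)$.
Then $\osc(\varphi_\tau-\varphi)\leq|\tau|\osc f$.
By (F2) and (F6), we have $E(\varphi_\tau)-E(\varphi)\geq\tau\int f\MA(\varphi_\tau)$.
With \eqref{CLN} we obtain
\begin{align}
F_\nu(\varphi_\tau)-F_\nu(\varphi)&\geq\tau\int f\,(\MA(\varphi_\tau)-\nu)+\int(\varphi+\tau f-\varphi_\tau)\,d\nu\label{variation1}\\
&\geq\tau\int f\,(\MA(\varphi)-\nu)-n\tau^2\osc f.\label{variation2}
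\end{align}

A Borel set $A$ is called \emph{admissible} if $\mu(A)>0$ and $\sup_{u\in\SQ}\int_A|u-u(o)|\,d\mu<\infty$.
The first part of the next lemma is an instance of a theorem of Nikishin and Yan \cite{Yan}.

\begin{lemma}\label{compactness}
Let $0<\varepsilon<1$.
\begin{enumerate}
\item There is an admissible set $A$ with $\mu(A)\geq1-\varepsilon$.
\item There is a finite set $F\subset\Xlin$ such that $d_\mu(u,v)\leq\varepsilon+\max_F|u-v|$ for all $u,v\in\SQ$ with $|u(o)|,|v(o)|\leq1$.
In particular, $\{u\in\SQ\mid u(o)=0\}$ is totally bounded for $d_\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
First, $\mu\{u<u(o)-t\}\to0$ as $t\to\infty$, uniformly in $u\in\SQ$.
Otherwise there are $\kappa>0$ and $u_j\in\CPSH$ with $\sup u_j=0$ and $\mu\{u_j<-2^j\}\geq\kappa$.
Then $\sum_{j\geq1}2^{-j}u_j$ is finite at $o$ and equals $-\infty$ on a set of measure at least $\kappa$, which is impossible.

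(i) The set $\mathscr G$ of all $g\in L^\infty(\mu)$ with $0\leq g\leq1$ and $\int g\,d\mu\geq1-\varepsilon/2$ is convex and weak-$*$ compact.
The function $\int g\cdot(T(o)+u(o)-u)\,d\mu$ on $\mathscr G\times\CPSH$ has a non-negative integrand, is affine in each variable, and is continuous in $g$.
By the first paragraph, its minimum over $g$ is bounded independently of $u$.
The minimax theorem yields a single $g$ for which it is bounded in $u$.
Take $A=\{g\geq1/2\}$.

(ii) Choose an admissible $A$ with $\mu(A)\geq1-\varepsilon/3$ and put $\nu=\mu|_A/\mu(A)$.
Choose $t\geq T(o)+1$ with $\mu\{u<-t\}\leq\varepsilon/6$ for all $u$ under consideration.
Put $u'=\max(u,-t)$ and $v'=\max(v,-t)$.
Then $d_\mu(u,v)\leq2\varepsilon/3+\int|u'-v'|\,d\nu$.
The function
\[
f=\tfrac12|u'-v'|=\max(u',v')-\tfrac12(u'+v')
\]
lies in $\CPSH-\CPSH$ and has oscillation at most $t$.
Since $A$ is admissible, $F_\nu$ is bounded above.
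Let $w$ be an FS function with $F_\nu(w)\geq\sup F_\nu-\eta^2$.
Inequality \eqref{variation2} with $\tau=-\eta$ gives $\int f\,d\nu\leq\int f\MA(w)+(1+nt)\eta$.
For small $\eta$ we can take $F=\Gamma(w)$.
\end{proof}

\begin{defi}
The \emph{defect} of $\varphi\in\CPSH$ is
\[
\df(\varphi)=\sup_{w\in\CPSH}\Bigl(\int\min\bigl((\varphi-w)_+,1\bigr)\,d\mu-E(\max(\varphi,w))+E(w)\Bigr)\in[0,1].
\]
It does not change if a constant is added to $\varphi$.
\end{defi}

\begin{lemma}\label{defect}
Let $\varphi,\psi\in\CPSH$ and $k\in\N$.
\begin{enumerate}
\item $\df(\max(\varphi,\psi))\leq\df(\varphi)+\df(\psi)$.
\item If $\psi\geq\varphi$, then $\df(\psi)\leq\df(\varphi)+d_\mu(\varphi,\psi)$.
\item If $\osc(\psi-\varphi)\leq k$, then $F_\mu(\psi)\leq F_\mu(\varphi)+k\df(\varphi)$.
\item If $f\in\CPSH-\CPSH$ and $\osc f\leq k$, then $|\int f(\MA(\varphi)-\mu)|\leq(n+1)k\sqrt{\df(\varphi)}$.
\item $\df(\varphi)=0$ if and only if $\MA(\varphi)=\mu$.
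\end{enumerate}
\end{lemma}

\begin{proof}
For (i), test $\varphi$ against $w$ and $\psi$ against $\max(\varphi,w)$, and add.
Statement (ii) holds because $E$ is increasing.
In (iii) we may assume that $\varphi-k\leq\psi\leq\varphi$.
Test $\varphi-i+1$ against $\max(\varphi-i,\psi)$ and sum over $i=1,\dots,k$.
This gives $E(\varphi)-E(\psi)\geq\int(\varphi-\psi)\,d\mu-k\df(\varphi)$, as claimed.

By (iii) and \eqref{variation2}, the left hand side of (iv) is at most $k\df(\varphi)/\tau+nk\tau$ for all $0<\tau\leq1$.
This proves (iv) and, by (F3), one implication in (v).
Conversely, (F2) and locality give
\[
E(\max(\varphi,w))-E(w)\geq\int(\varphi-w)_+\MA(\max(\varphi,w))=\int(\varphi-w)_+\MA(\varphi).\qedhere
\]
\end{proof}

The following result plays the role of Dinew's uniqueness theorem \cite{Di}.
Envelopes of the form $P(\varphi+\tau(\psi-\varphi))$ with large $\tau$ are used for stability estimates over $\mathbb C$ in \cite{LPT}.

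\begin{prop}\label{rigidity}
Let $\varphi_j,\psi_j\in\CPSH$ be sequences whose defects tend to zero, and put $h_j=\psi_j-\varphi_j$.
Then $h_j-h_j(o)\to0$ uniformly on every bounded set $B$.
\end{prop}

\begin{proof}
Assume first that $\osc h_j$ is bounded.
Then $I(\varphi_j,\psi_j)\to0$ by Lemma \ref{defect}(iv).
Fix $\tau\in\R$ and put $v_j=P(\varphi_j+\tau h_j)$.
Lemmas \ref{cauchy} and \ref{defect}(iv) show that $\int h_j(\MA(v_j)-\mu)\to0$.
So by \eqref{variation1} and Lemma \ref{defect}(iii), the non-negative functions $\varphi_j+\tau h_j-v_j$ tend to zero in $L^1(\mu)$.

Let $M_A$ denote the $\mu$-average over a fixed admissible set $A$.
There is a constant $C$ with $|u(x)-M_A(u)|\leq C$ for all $u\in\CPSH$ and $x\in B\cup\{o\}$.
For large $j$ we therefore have
\[
\tau\bigl(h_j(x)-M_A(h_j)\bigr)\geq(v_j-\varphi_j)(x)-M_A(v_j-\varphi_j)-1\geq-2C-1
\]
for all these $x$.
The constant $C$ does not depend on $\tau$.
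Letting $\tau\to\pm\infty$ proves the claim in this case.

In general we may assume that $h_j(o)=0$.
If the claim fails, then after passing to a subsequence and possibly exchanging $\varphi_j$ and $\psi_j$, we have $h_j(x_j)\geq\delta>0$ for some $x_j\in B$.
By Lemma \ref{defect}(i), the defects of $\max(\varphi_j,\psi_j)$ and $\max(\varphi_j,\psi_j-\delta)$ tend to zero.
The difference of these functions takes values in $[0,\delta]$.
It equals $0$ at $o$ and $\delta$ at $x_j$, which contradicts the first case.
\end{proof}

\section{Random nodes}

Products of measures are Radon products, so Fubini's theorem holds for Borel functions.
Let $z$ be either the empty tuple or one fixed point of $\Xlin$.
We consider $y=(z,a_1,\dots,a_p)\in(\Xan)^{N-1}$, where the $a_i$ are independent with law $\mu$, and we write $\EE$ for the expectation.

Almost surely $D(o,y)>-\infty$.
Indeed, $D(z,o,\dots,o)$ is finite, and by Lemma \ref{pluecker}(ii) the determinant stays finite when an entry $o$ is replaced by a point outside a pluripolar set.
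The same argument applies to the other configurations below.

\begin{lemma}\label{one-node}
Let $y'$ be obtained from $y$ by replacing $a_1$ with an independent copy $a_0$.
For every $x\in\Xlin$ we have $\EE|u_y(x)-u_{y'}(x)|\to0$ as $m\to\infty$.
\end{lemma}

\begin{proof}
Put $r=(z,a_2,\dots,a_p)$.
Almost surely, the set $\Omega_r=\{a\mid D(a,o,r)>-\infty\}$ has full measure and contains $\Xlin$.
For $a,b\in\Omega_r$ define
\begin{align*}
G_r(a,b)&=u_{(o,r)}(a)-u_{(b,r)}(a)\\
&=\tfrac1m\bigl(D(a,o,r)+D(b,o,r)-D(a,b,r)-D(o,o,r)\bigr).
\end{align*}
This kernel is symmetric.
Lemma \ref{pluecker}(iii), first with $c=d=o$ and then with $d=o$, gives
\[
G_r(a,b)\geq0,\qquad G_r(a,b)\geq\min\{G_r(a,c),G_r(c,b)\}.
\]
So $g_r=G_r(\cdot,x)$ satisfies $0\leq g_r\leq G_r(x,x)\leq t_0\coloneqq T(o)+T(x)$.
We have $u_y(x)-u_{y'}(x)=g_r(a_0)-g_r(a_1)$.
It is therefore enough to prove
\begin{equation}\label{constant}
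\EE\Bigl\|g_r-\int g_r\,d\mu\Bigr\|_{L^2(\mu)}\longrightarrow0 .
\end{equation}

Let $f$ be a bounded Borel function with $\int f\,d\mu=0$ which vanishes outside an admissible set.
Put $\sigma=f\mu$.
Then $G_r$ is integrable for $|\sigma|\otimes|\sigma|$.
For fixed $t\geq0$, any two of the sets $Z_a=\{b\mid G_r(a,b)>t\}$ are equal or disjoint, and $a\in Z_a$ if $Z_a$ is non-empty.
Summing over the distinct ones, we get
\[
(\sigma\otimes\sigma)\{G_r>t\}=\sum_Z\sigma(Z)^2\geq\sigma\{g_r>t\}^2 .
\]
Integration over $t$ and the Cauchy--Schwarz inequality yield
\[
\Bigl(\int g_r\,d\sigma\Bigr)^2\leq t_0\iint G_r\,d\sigma\,d\sigma=-t_0\int H(b,r)f(b)\,d\mu(b),
\]
where $H(y)=\int u_y\,d\sigma$.
The function $H$ is symmetric in the nodes, and $|H|\leq C_f$ with $C_f$ independent of $m$.
Since the $f(a_i)$ are independent and have mean zero, we obtain
\begin{equation}\label{bessel}
\EE\Bigl(\int g_rf\,d\mu\Bigr)^2\leq-t_0\,\EE\Bigl(H(y)\cdot\frac1p\sum_{i=1}^pf(a_i)\Bigr)\leq\frac{t_0C_f\|f\|_{L^2(\mu)}}{\sqrt p}.
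\end{equation}

By Lemma \ref{compactness}(i), these functions $f$ are dense among the elements of $L^2(\mu)$ with mean zero.
By Lemma \ref{compactness}(ii), the uniformly bounded functions $g_r=u_{(o,r)}-u_{(x,r)}$ lie in a totally bounded subset of $L^2(\mu)$ which is independent of $m$ and $r$.
Given $\varepsilon>0$, there are thus finitely many $f_j$ as above such that the norm in \eqref{constant} is always at most $\varepsilon+\max_j|\int g_rf_j\,d\mu|$.
Now \eqref{constant} follows from \eqref{bessel}.
\end{proof}

\begin{theo}\label{random}
There are elements of $\CPSH$ with arbitrarily small defect.
As $\df(\varphi)\to0$, the functions $\varphi-\varphi(o)$ converge uniformly on bounded sets to a function $U_\mu\colon\Xlin\to\R$.
For every choice of $z$ and every $x\in\Xlin$, we have $\EE|u_y(x)-U_\mu(x)|\to0$ as $m\to\infty$.
\end{theo}

\begin{proof}
Let $0<\varepsilon<1/2$, and choose $F$ as in Lemma \ref{compactness}(ii) with $o,x\in F$.
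The restrictions to $F$ of the $u\in\SQ$ with $u(o)=0$ form a bounded subset of $\R^F$.
On this subset choose a finite partition of unity by non-zero Lipschitz functions $\chi\geq0$ whose supports have diameter at most $\varepsilon$ for the maximum norm.
We write $\chi(u)$ for $\chi(u|_F)$.
By Proposition \ref{majorant}, there is $\psi_\chi\in\CPSH$ such that
\begin{equation}\label{cell}
\chi(u)>0\quad\Longrightarrow\quad u\leq\psi_\chi\ \text{ on }\Xan\quad\text{and}\quad\psi_\chi\leq u+2\varepsilon\ \text{ on }F.
\end{equation}
For such $u$ we have $d_\mu(u,\psi_\chi)\leq3\varepsilon$.
Call $\chi$ \emph{essential} if $\limsup_m\EE\chi(u_y)>0$.
At least one $\chi$ is essential.
We claim that $\df(\psi_\chi)\leq3\varepsilon$ for every essential $\chi$.

Fix $w\in\CPSH$ and put $v_m=\vol_m(\max(\psi_\chi,w),w)$.
Consider the configuration $(z,a_0,\dots,a_p)$ of $N$ points.
Let $u^i$ be the function \eqref{formula} for this configuration with $a_i$ omitted.
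The Lagrange function of the node $a_i$ is $u^i-u^i(a_i)$.
Put $\chi_i=\chi(u^i)$ and $b_i=\min((u^i-w)_+(a_i),1)$.
Lemma \ref{lagrange}, applied to the nodes with $\chi_i>0$, gives
\[
\sum_{i=0}^p\bigl(\chi_ib_i-|\chi_i-\chi_0|\bigr)\leq\chi_0\sum_{\chi_i>0}b_i\leq\chi_0Nv_m .
\]
Since $a_i$ is independent of $u^i$, we have
\[
\EE(\chi_ib_i)\geq\EE\chi(u_y)\cdot\Bigl(\int\min((\psi_\chi-w)_+,1)\,d\mu-3\varepsilon\Bigr).
\]
The number $\EE|\chi_i-\chi_0|$ is the same for all $i\geq1$, and it tends to zero by Lemma \ref{one-node}.
Take expectations, divide by $N$, and let $m\to\infty$ along a subsequence on which $\EE\chi(u_y)$ has a positive limit.
By (F5) we get
\[
\int\min((\psi_\chi-w)_+,1)\,d\mu-3\varepsilon\leq E(\max(\psi_\chi,w))-E(w).
\]
This proves the claim.
The first two assertions of the theorem follow from it and from Proposition \ref{rigidity}.

With probability tending to one, $\chi(u_y)>0$ for some essential $\chi$.
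By \eqref{cell}, the value $u_y(x)$ is then within $2\varepsilon$ of $\psi_\chi(x)-\psi_\chi(o)$.
The latter is arbitrarily close to $U_\mu(x)$ if $\varepsilon$ is small.
So $u_y(x)\to U_\mu(x)$ in probability.
As $u_y(x)$ is uniformly bounded, the last assertion follows.
\end{proof}

\section{The Monge--Amp\`ere equation}

We prove the theorems of the introduction in reverse order.

\begin{proof}[Proof of Theorem \ref{intro-general}]
(i) The limit exists by Theorem \ref{random}.
Choose $\varphi_j\in\CPSH$ with $\varphi_j(o)=0$ and $\df(\varphi_j)\to0$.
Then $\varphi_j\to U_\mu$ on $\Xlin$, and Corollary \ref{limits} provides a net which decreases to $U_\mu$.

Let $(\psi_i)$ be any such net.
Let $0<\varepsilon<1/2$ and choose $F\ni o$ as in Lemma \ref{compactness}(ii).
For large $i$ we have $\psi_i\leq U_\mu+\varepsilon$ on $F$.
Fix such an $i$.
For large $j$ we have $|\varphi_j-U_\mu|\leq\varepsilon$ on $F$, and $\varphi_j\leq\psi_i+\varepsilon$ on $\Xan$ by Lemma \ref{hartogs}.
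Lemma \ref{defect}(ii) gives $\df(\psi_i)\leq\df(\varphi_j)+4\varepsilon$.
Hence $\df(\psi_i)\to0$, and $\MA(\psi_i)\to\mu$ by Lemma \ref{defect}(iv) and (F3).

(ii) If $\varphi$ is a continuous solution, then $\mu$ is non-pluripolar by \eqref{integrable}.
We have $\df(\varphi)=0$ by Lemma \ref{defect}(v), so $\varphi-\varphi(o)=U_\mu$ on $\Xlin$.
As $\Xlin$ is dense, this also gives uniqueness.
Conversely, let $f$ be a continuous extension of $U_\mu$.
Corollary \ref{limits}(i) and density show that $f=P(f)\in\CPSH$.
Now apply (i) to the constant net $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro-support}]
If $\Sigma$ is not bounded, choose $x_j\in\Sigma$ with $T(x_j)\geq4^j$.
For $\mu=\sum_{j\geq1}2^{-j}\delta_{x_j}$, the integrals $\int(\sup u-u)\,d\mu$ with $u\in\CPSH$ are unbounded.
By \eqref{integrable}, there is no continuous solution.

Now let $\Sigma$ be bounded and let $\mu$ be supported on $\Sigma$.
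Pluripolar sets do not meet $\Xlin$, so $\mu$ is non-pluripolar.
Put
\[
v=\sup\{w\in\CPSH\mid w\leq U_\mu\text{ on }\Sigma\}.
\]
For $\varepsilon>0$, Proposition \ref{majorant} gives $\psi\in\CPSH$ with $\psi\geq v$ and with $\psi\leq U_\mu+\varepsilon$ on $\Sigma$.
Then $\psi-\varepsilon\leq v\leq\psi$, and hence $v\in\CPSH$.
The functions $\varphi_j$ of the previous proof satisfy $\varepsilon_j=\sup_\Sigma|\varphi_j-U_\mu|\to0$.
We have $v\geq\varphi_j-\varepsilon_j$ on $\Xan$ and $v\leq\varphi_j+\varepsilon_j$ on $\Sigma$.
So Lemma \ref{defect}(ii) gives $\df(v)=0$.
Thus $\varphi=v-v(o)$ is a continuous solution, and it extends $U_\mu$.

It remains to bound $h=\varphi-u_y$ for random $y\in\Sigma^{N-1}$.
Fix $\varepsilon>0$.
By Lemma \ref{hartogs} and Theorem \ref{random}, we have $h\geq-2\varepsilon$ on $\Xan$ with probability tending to one.
For the upper bound put $J=\{i\mid h(y_i)>\varepsilon\}$, and note that $h(y_N)=h(o)=0$.
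Theorem \ref{random} with $z=x$ shows that $u_y(y_1)\to\varphi(y_1)$ in probability for every fixed value $x\in\Sigma$ of $y_1$.
Integrating over $y_1$, we get $\EE|J|/N\to0$.

Take $\kappa$ from Lemma \ref{peak}, for some $t>\sup_\Sigma T+\osc\varphi$.
With probability tending to one we have $|J|<\kappa N$.
In this event, every $x\in\Sigma$ has an $\varepsilon$-peaking section $s$ with $\ell_i(s)=0$ for all $i\in J$.
Lemma \ref{fekete}(ii) then gives $h\leq2\varepsilon+1/m$ on $\Sigma$.
A second application of that lemma, now with Lemma \ref{peak}(i), gives $h\leq3\varepsilon+2/m$ on $\Xan$.
Hence $\sup|h|\to0$ in probability.

Finally, $\sup|h|$ is bounded independently of $y$ and of large $m$.
Indeed, $u_y\leq T(o)$ and $u_y(y_i)\geq-\sup_\Sigma T$, and Lemma \ref{fekete}(ii) applies once more.
So the convergence holds in mean.
\end{proof}

\begin{lemma}\label{skeleton}
Let $K$ be discretely valued and let $\Sigma$ be the skeleton of a projective SNC-model $\SX$.
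Then $\Sigma$ is bounded, and every net in $\SQ$ which converges pointwise on $\Xlin$ to a real function converges uniformly on $\Sigma$.
\end{lemma}

\begin{proof}
The skeleton is a finite union of simplices of dimension at most $n$.
Their points are monomial valuations, and their rational points are divisorial \cite[\S\S 2.4, 3.1]{MN}.
A divisorial point comes from a component of the special fiber of a normal model to which a power of $L$ has an ample extension.
So it lies in some $\Gamma(w)\subset\Xlin$.

Extend $L$ to $\SX$ and write the model metric as $\metr e^{g}$.
For $s\in V_m$, the function $m^{-1}\log\|s\|+g$ is a maximum of affine functions on each simplex.
Hence $u+g$ is convex on each simplex for all $u\in\SQ$.

Let $\tau$ be any simplex of dimension at most $n$, with barycenter $b$.
For $x\in\tau$ there is $x'\in\tau$ with $(n+1)b=x+nx'$.
If $f$ is convex on $\tau$ and $f_\tau$ is its maximum on the vertices, we get
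\[
(n+1)f(b)-nf_\tau\leq f\leq f_\tau\quad\text{on }\tau .
\]
Applied to $f=u-\sup u+g$ on the simplices of $\Sigma$, this shows that $\Sigma$ is bounded.
By Corollary \ref{limits}, the limit of a net as in the statement is then continuous on $\Sigma$.
The same inequalities on the simplices of a fine triangulation now give uniform convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro-skeleton}]
The solution $\varphi$ exists by Lemma \ref{skeleton} and Theorem \ref{intro-support}, and it is the continuous extension of $U_\mu$.
Assume that $\mu_{y(m)}\to\mu$ and write $u_m=u_{y(m)}$.

We first show that $u_m\to\varphi$ pointwise on $\Xlin$.
By Tychonoff's theorem, it suffices to identify the limit $U$ of a convergent subnet.
Let $x\in\Xlin$ and $\varepsilon>0$.
Corollary \ref{limits} gives $\psi\in\CPSH$ with $\psi\geq U+\varepsilon$ on $\Xlin$ and $\psi\leq U+2\varepsilon$ on $\Sigma\cup\{o,x\}$.
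By Lemma \ref{hartogs}, eventually $u_m\leq\psi$ along the subnet.
For $w\in\CPSH$, Lemmas \ref{fekete}(i) and \ref{lagrange} then yield
\[
\frac{N-1}{N}\int(u_m-w)_+\,d\mu_{y(m)}\leq\vol_m(\max(\psi,w),w).
\]
By Lemma \ref{skeleton} and (F5), we obtain in the limit
\[
\int(U-w)_+\,d\mu\leq E(\max(\psi,w))-E(w).
\]
Hence $\df(\psi)\leq2\varepsilon$.
Letting $\varepsilon\to0$, we conclude from Theorem \ref{random} that $U(x)=U_\mu(x)=\varphi(x)$.

Lemma \ref{hartogs} now gives $\limsup_m\sup(u_m-\varphi)\leq0$.
By Lemma \ref{skeleton}, we have $u_m\to\varphi$ uniformly on $\Sigma\cup\{o\}$.
So Lemmas \ref{peak}(i) and \ref{fekete}(ii) give $\limsup_m\sup(\varphi-u_m)\leq0$.
This proves uniform convergence on $\Xan$.

Conversely, assume that $u_m\to\varphi$ uniformly.
If a subsequence of $(\mu_{y(m)})$ converges weakly to $\nu$, then the first part applied to this subsequence shows that $\MA(\varphi)=\nu$.
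Thus $\nu=\mu$, and $\mu_{y(m)}\to\mu$ by compactness.
\end{proof}

\begin{rem}
The only properties of the skeleton used in the last proof are those of Lemma \ref{skeleton} and the fact that it is a compact metrizable space.
So Theorem \ref{intro-skeleton} holds also for every finite set $\Sigma\subset\Xlin$, over any $K$.
Smoothness of $X$ entered the proofs of Theorems \ref{intro-support} and \ref{intro-general} only through Theorem \ref{envelope}.
They remain valid for every geometrically integral projective variety on which the envelopes $P(f)$ are continuous.
\end{rem}

\begin{thebibliography}{GJKM19}

\bibitem[Ber13]{Be13}
R.~J. Berman, \emph{Statistical mechanics of permanents, real Monge--Amp\`ere equations and optimal transport}, arXiv:1302.4045.

\bibitem[Ber17]{Be17}
R.~J. Berman, \emph{Large deviations for Gibbs measures with singular Hamiltonians and emergence of K\"ahler--Einstein metrics}, Comm. Math. Phys. 354 (2017), arXiv:1609.05422.

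\bibitem[Ber21]{Be21}
R.~J. Berman, \emph{K\"ahler--Einstein metrics and Archimedean zeta functions}, arXiv:2112.04791.

\bibitem[B\l o03]{Bl}
Z.~B\l ocki, \emph{Uniqueness and stability for the complex Monge--Amp\`ere equation on compact K\"ahler manifolds}, Indiana Univ. Math. J. 52 (2003).

\bibitem[BE21]{BE}
S.~Boucksom, D.~Eriksson, \emph{Spaces of norms, determinant of cohomology and Fekete points in non-Archimedean geometry}, Adv. Math. 378 (2021), arXiv:1805.01016.

\bibitem[BFJ15]{BFJ15}
S.~Boucksom, C.~Favre, M.~Jonsson, \emph{Solution to a non-Archimedean Monge--Amp\`ere equation}, J. Amer. Math. Soc. 28 (2015).

\bibitem[BFJ16]{BFJ16}
S.~Boucksom, C.~Favre, M.~Jonsson, \emph{Singular semipositive metrics in non-Archimedean geometry}, J. Algebraic Geom. 25 (2016).

\bibitem[BGM22]{BGM}
S.~Boucksom, W.~Gubler, F.~Martin, \emph{Differentiability of relative volumes over an arbitrary non-Archimedean field}, Int. Math. Res. Not. (2022), arXiv:2004.03847.

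\bibitem[BJ22]{BJ22}
S.~Boucksom, M.~Jonsson, \emph{Global pluripotential theory over a trivially valued field}, Ann. Fac. Sci. Toulouse Math. 31 (2022).

\bibitem[BJ23]{BJ23}
S.~Boucksom, M.~Jonsson, \emph{Measures of finite energy in pluripotential theory: a synthetic approach}, arXiv:2307.01697.

\bibitem[BGJ$^+$20]{BGJKM}
J.~I. Burgos Gil, W.~Gubler, P.~Jell, K.~K\"unnemann, F.~Martin, \emph{Differentiability of non-archimedean volumes and non-archimedean Monge--Amp\`ere equations}, Algebr. Geom. 7 (2020).

\bibitem[Din09]{Di}
S.~Dinew, \emph{Uniqueness in $\mathcal E(X,\omega)$}, J. Funct. Anal. 256 (2009).

\bibitem[DW92]{DW}
A.~Dress, W.~Wenzel, \emph{Valuated matroids}, Adv. Math. 93 (1992).

\bibitem[Fan25]{Fang}
Y.~Fang, \emph{Metrized ample line bundles in non-Archimedean geometry II}, arXiv:2511.21835.

\bibitem[FGK25]{FGK}
Y.~Fang, W.~Gubler, K.~K\"unnemann, \emph{On the non-Archimedean Monge--Amp\`ere equation in mixed characteristic}, Nagoya Math. J. 259 (2025), 548--561, arXiv:2203.12282.

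\bibitem[FHX26]{FHX}
Y.~Fang, J.~Han, M.~Xia, \emph{The envelope property for unibranch projective varieties}, arXiv:2611.26301.

\bibitem[GJKM19]{GJKM}
W.~Gubler, P.~Jell, K.~K\"unnemann, F.~Martin, \emph{Continuity of plurisubharmonic envelopes in non-archimedean geometry and test ideals}, Ann. Inst. Fourier 69 (2019), 2331--2376.

\bibitem[KLSS26]{KLSS}
N.~Kalinin, E.~Lupercio, H.~Serrano, M.~Shkolnikov, \emph{Many-point tropical relaxation and the Monge--Amp\`ere equation}, arXiv:2607.25878.

\bibitem[LPT21]{LPT}
C.~H. Lu, T.-T. Phung, T.-D. T\^o, \emph{Stability and H\"older regularity of solutions to complex Monge--Amp\`ere equations on compact Hermitian manifolds}, Ann. Inst. Fourier 71 (2021).

\bibitem[MN15]{MN}
M.~Musta\c{t}\u{a}, J.~Nicaise, \emph{Weight functions on non-Archimedean analytic spaces and the Kontsevich--Soibelman skeleton}, Algebr. Geom. 2 (2015).

\bibitem[Wu26]{Wu}
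L.~Wu, \emph{On the local theory of non-archimedean psh functions}, arXiv:2609.27610.

\bibitem[Yan80]{Yan}
J.-A. Yan, \emph{Caract\'erisation d'une classe d'ensembles convexes de $L^1$ ou $H^1$}, S\'eminaire de Probabilit\'es XIV, Lecture Notes in Math. 784, Springer, 1980.

\bibitem[YZ17]{YZ}
X.~Yuan, S.-W. Zhang, \emph{The arithmetic Hodge index theorem for adelic line bundles}, Math. Ann. 367 (2017).

\end{thebibliography}

\end{document}
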